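\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\n}{\mathbf n}
\newcommand{\e}{\mathbf e}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\ngl}{\operatorname{neg}}
\newcommand{\Din}{D^{\mathrm{in}}}
\newcommand{\Dout}{D^{\mathrm{out}}}

\title{Sharp estimates for the (near) critical Ising model's\\ two-point function in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

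\begin{document}
\maketitle

\begin{abstract}
We show that the (near) critical two-point function of the nearest-neighbour Ising model on $\Z^4$ is bounded below by $c|x|^{-2}$. This matches the infrared bound and removes the logarithm from the estimate of Duminil-Copin and Panis. The proof establishes that $\xi_2(\beta)^2/\chi(\beta)$ has a finite positive limit at $\beta_c$, where $\xi_2$ is the second-moment correlation length and $\chi$ the susceptibility. We deduce that, in every dimension $d\ge4$, the critical two-point function is asymptotic to $A_d|x|_2^{2-d}$ and the critical scaling limit is the Gaussian free field.
\end{abstract}

\section{Introduction}

We consider the Ising model on $\Z^d$ at inverse temperature $\beta$, that is, the limit $\langle\cdot\rangle_\beta$ as $\Lambda\nearrow\Z^d$ of the measures
\[
\langle F\rangle_{\Lambda,\beta}=\frac1{Z_{\Lambda,\beta}}\sum_{\sigma\in\{\pm1\}^\Lambda}F(\sigma)\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\sigma_x\sigma_y\Big).
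\]
Write $|\cdot|$ for the sup norm, $|\cdot|_p$ for the $\ell^p$ norm and $\Lambda_r=[-r,r]^d\cap\Z^d$. Set
\[
G_\beta(x)=\langle\sigma_0\sigma_x\rangle_\beta,\qquad \chi(\beta)=\sum_xG_\beta(x),\qquad \chi_r(\beta)=\sum_{x\in\Lambda_r}G_\beta(x),
\]
and $\beta_c=\inf\{\beta:\chi(\beta)=\infty\}$. For $d\ge3$ and $\beta\le\beta_c$, the infrared bound \cite{FSS}, the Messager--Miracle-Sol\'e (MMS) inequalities \cite{MMS} and the spectral representation (see \cite[Section 5]{ADC}) give
\begin{equation}\label{eq:basic}
G_\beta(x)\le \frac C{|x|^{d-2}},\qquad G_\beta(y)\le G_\beta(x)\ \text{ if }|y|\ge d|x|,\qquad |G_\beta(x)-G_\beta(x\pm\e_i)|\le \frac C{|x|^{d-1}}.
\end{equation}
The first bound is expected to be sharp at $\beta_c$ for all $d\ge4$. This includes the upper critical dimension $d=4$, where other quantities such as $\chi$ should carry logarithmic corrections. Let us review what is known.

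When a small parameter is available, one has $G_{\beta_c}(x)\sim A|x|_2^{2-d}$. The lace expansion proves this for the Ising model in very high dimensions \cite{Sak07,Sak22} and for the weakly coupled $\varphi^4$ model when $d\ge5$ \cite{BHH}. The renormalisation group proves it for the weakly coupled $\varphi^4$ model when $d=4$ \cite{GK,ST}.

Without a small parameter, the best lower bounds are those of Duminil-Copin and Panis \cite[Theorem 1.4]{DCP}. For $\beta\le\beta_c$ and $2\le|x|\le L(\beta)$, where $L(\beta)$ is the sharp length of \cite[Definition 1.1]{DCP},
\begin{equation}\label{eq:DCP}
G_\beta(x)\ge\frac c{|x|^{d-2}}\quad(d\ge5),\qquad\qquad G_\beta(x)\ge\frac c{|x|^2\log|x|}\quad(d=4).
\end{equation}
The same logarithm appears in the recent extension to a magnetic field \cite{Pan26}. The critical scaling limits are known to be Gaussian for $d\ge5$ \cite{Aiz,Fro} and for $d=4$ \cite{ADC}, but these works do not identify the covariance.

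In this paper we remove the logarithm from \eqref{eq:DCP} and then obtain exact asymptotics for every $d\ge4$. The four-dimensional argument is written for the Ising model only. We do not treat the $\varphi^4$ model in $d=4$, and we do not improve the results of \cite{DCP} in $d=3$.

\subsection{The main theorem: the second moment of the two-point function}

For $\beta<\beta_c$, let $\xi_2(\beta)^2=\chi(\beta)^{-1}\sum_x|x|_2^2G_\beta(x)$.

\begin{Thm}\label{thm:main}
Let $d=4$. There exists $\mu\in(0,\infty)$ such that, as $\beta\nearrow\beta_c$,
\[
\frac{\xi_2(\beta)^2}{\chi(\beta)}=\mu+O\big((\log\chi(\beta))^{-1/5}\big).
\]
\end{Thm}

Here is the idea of the proof. The $\beta$-derivative of $\xi_2^2/\chi$ is expressed through two random currents, started at neighbouring vertices and required not to meet. It compares the mean square distance between their endpoints with the value $2\xi_2^2$ for unconstrained currents. The two currents meet at distances comparable to $L(\beta)$ with probability at most $(\log\chi)^{-0.9}$. This is not summable over scales. However, if they meet at a single place $z$ and leave it as free currents, the mean square distance is again $2\xi_2^2$, so the first order cancels. What remains requires a second meeting, and is summable.

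We build on Aizenman and Duminil-Copin \cite{ADC}. Decoupling a current by switching at a point of its cluster, and bounding intersection probabilities by counting intersections at smaller scales, are their ideas; the latter is guided by the analogy with random walks \cite{Law}. We need sharper versions of both (Theorem \ref{thm:mix} and Proposition \ref{prop:lambda}). Differentiating in $\beta$ goes back to \cite{Aiz,AG}, and \eqref{eq:DCP} serves as an a priori bound throughout.

Theorem \ref{thm:main} gives the optimal pointwise bound.

\begin{Thm}\label{thm:lower}
Let $d=4$. There exists $c>0$ such that, for all $\beta\in[\beta_c/2,\beta_c]$ and all $x$ with $1\le|x|\le c\sqrt{\chi(\beta)}$,
\[
\langle\sigma_0\sigma_x\rangle_\beta\ge\frac c{|x|^2}.
\]
In particular, this holds for every $x\ne0$ at $\beta_c$.
\end{Thm}

\begin{proof}
Let $\beta\in[\beta_c/2,\beta_c)$. Markov's inequality gives $\chi\le2\chi_{2\xi_2}$. By Theorem \ref{thm:main}, $\chi$ and $\xi_2^2$ are comparable. By \eqref{eq:basic}, there is therefore $\delta>0$ such that $\chi_{\delta\xi_2}\le\chi/4$ whenever $\delta\xi_2\ge1$. Hence some $y$ with $\delta\xi_2<|y|\le2\xi_2$ has $G_\beta(y)\ge c_1/\chi$. The MMS inequalities extend this bound to all $x$ with $1\le|x|\le c\sqrt\chi$.

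Decrease $c$ so that $c\sqrt{\chi(\beta_c/2)}\le1$. Given $\beta$ and $x$ as in the statement, choose $\beta'\le\beta$ with $c\sqrt{\chi(\beta')}=|x|$, and use $G_\beta\ge G_{\beta'}$.
\end{proof}

\subsection{Applications}

\paragraph{Exact asymptotics.} Once the infrared bound is known to be sharp, reflection positivity identifies the limit. The proof combines coordinate and diagonal reflections. Qiu \cite{Qiu} recently used these two families, with a different argument, to prove rotational invariance of limiting two-point functions in $d=3$.

\begin{Thm}\label{thm:asymp}
Let $d\ge4$. There exists $A_d\in(0,\infty)$ such that, as $|x|\to\infty$,
\[
\langle\sigma_0\sigma_x\rangle_{\beta_c}=\frac{A_d+o(1)}{|x|_2^{d-2}}.
\]
\end{Thm}

\begin{proof}
Let $\beta<\beta_c$ and $w\in\{\e_1,\e_1+\e_2\}$. The model is reflection positive with respect to the hyperplanes $x\cdot w=0$ and $x\cdot w=-|w|_2^2/2$ \cite{FILS}. Hence
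\[
n\mapsto\sum_{x\perp w}e^{ip\cdot x}G_\beta(x+nw),\qquad n\ge0,
\]
is the moment sequence of a positive measure on $[0,1]$. Sum over $n\in\Z$. Along any line parallel to $w$, the function $\widehat G_\beta(p)$ (if $w=\e_1$) or $\widehat G_\beta(p)+\widehat G_\beta(p+\pi w)$ (if $w=\e_1+\e_2$) is then a positive mixture of functions $1/(a+bE)$, where $a,b\ge0$ and $E=1-\cos(p\cdot w)$. Such a mixture decreases in $E$ and its product with $E$ increases. By Cauchy--Schwarz, its reciprocal is concave in $E$.

Let $\widehat G(p)$, $p\neq0$, be the limit of $\widehat G_\beta(p)$ along an ultrafilter as $\beta\nearrow\beta_c$. It inherits these properties and the infrared bound $\widehat G(p)\le C|p|^{-2}$. Being monotone in each $|p_i|$, it equals the Fourier transform of $G_{\beta_c}$ almost everywhere. By monotonicity, $t^2\widehat G(t\e_1)$ has a limit $a_0$ as $t\to0$. If $a_0=0$, then $\widehat G(p)\le\widehat G(|p|\e_1)=o(|p|^{-2})$, so $\chi_r(\beta_c)=o(r^2)$. This contradicts Theorem \ref{thm:lower} if $d=4$ and \eqref{eq:DCP} if $d\ge5$. Thus $a_0>0$.

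Take $r_n\to\infty$, and let $f(p)$ be the limit of $r_n^{-2}\widehat G(p/r_n)$ along an ultrafilter. The term $\widehat G(p/r_n+\pi w)$ is bounded and does not contribute. So $1/f$ is increasing and concave in each $p_i^2$, and also in $(p_i\pm p_j)^2$ when $p_i\mp p_j$ and the other coordinates are fixed. In particular $f(p)\ge f(|p|_1\e_1)>0$. The function
\[
\Delta(p)=1/f(p)-|p|_2^2/a_0
\]
has the same concavity properties and vanishes on the axes.

A concave function on a half-line which is bounded below is nondecreasing. Since $1/f(p)\ge p_i^2/a_0$, it follows that $\Delta$ is nondecreasing in each $|p_i|$. Hence $\Delta\ge0$. For the same reason, $\Delta$ is now nondecreasing in each $|p_i\pm p_j|$. Thus $\Delta(p_1,p_2,\dots)\le\Delta(|p_1|+|p_2|,0,\dots)$, and by iteration $\Delta(p)\le\Delta(|p|_1\e_1)=0$.

We have shown that $r^{-2}\widehat G(p/r)\to a_0|p|_2^{-2}$ for each $p\ne0$. By dominated convergence, $r^{d-2}G_{\beta_c}(\lfloor rx\rfloor)\to A_d|x|_2^{2-d}$ in the sense of distributions. The gradient bound in \eqref{eq:basic} makes the convergence locally uniform away from $0$.
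\end{proof}

\paragraph{The scaling limit.} Let $d\ge4$ and let $f$ be continuous with compact support. At $\beta_c$, the variable $r^{-(d+2)/2}\sum_xf(x/r)\sigma_x$ is asymptotically Gaussian by \cite{Aiz,Fro} and \cite[Proposition 1.4]{ADC}. By Theorem \ref{thm:asymp}, its variance tends to $A_d\iint f(x)f(y)|x-y|_2^{2-d}\,dx\,dy$. The critical spin field therefore converges, in finite-dimensional distributions, to a multiple of the Gaussian free field.

\paragraph{The bubble diagram.} For $d=4$, Theorem \ref{thm:asymp} gives
\[
\sum_{x\in\Lambda_n}G_{\beta_c}(x)^2=(2\pi^2A_4^2+o(1))\log n.
\]
The lower bound in \cite[Remark 1.9]{DCP} is of order $\sqrt{\log\log n}$.

\section{Proof of Theorem \ref{thm:main}: mixing of random currents}

\subsection{Conventions and a priori bounds}

From now on $d=4$ and $\beta<\beta_c$ is close to $\beta_c$. We drop $\beta$ from the notation and set
\[
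L=L(\beta),\qquad k=\log L,\qquad G(x,y)=G(y-x),\qquad H(x,y)=H(y-x)=(1+|y-x|)^{-2}.
\]
We write $\Lambda_r(z)=z+\Lambda_r$. The symbols $\lesssim$ and $\asymp$ hide constants independent of $\beta$. Besides \eqref{eq:basic}, we use the following published bounds:
\begin{gather}
G(x)\lesssim H(x)e^{-c|x|/L}\ \text{ for all }x,\qquad G(x)\gtrsim H(x)/k\ \text{ for }|x|\le L,\label{eq:apriori}\\
\frac1{\beta_c-\beta}\lesssim\chi\lesssim\frac{|\log(\beta_c-\beta)|}{\beta_c-\beta},\label{eq:AG}\\
\chi_R/R^2\lesssim\chi_r/r^2\quad\text{for }1\le r\le R.\label{eq:sliding}
\end{gather}
They come from \cite[Section 1.1 and Theorem 1.4]{DCP}, \cite{AG} and \cite[Theorem 5.6]{ADC} respectively. They imply
\begin{equation}\label{eq:Lchi}
L^2/k\lesssim\chi\lesssim L^2,\qquad k\asymp\log\chi\asymp|\log(\beta_c-\beta)|,\qquad L\lesssim\frac{|\log(\beta_c-\beta)|}{\sqrt{\beta_c-\beta}}.
\end{equation}
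Fix the scales
\[
K=k^{0.01},\qquad\Theta=\exp(k^{0.01}),\qquad\Xi=\exp(k^{0.03}),\qquad\ell=L^{1/10}.
\]

Let $\zeta(r)=\sup_{R\ge r}\chi_R/R^2$, which is decreasing and comparable to $\chi_r/r^2$. Let $\zeta_0=\zeta(\ell)$. We have $1/k\lesssim\zeta(r)\lesssim1$ for $r\le L$. The MMS inequalities and the bound $\chi\le2\chi_{2\xi_2}$ give
\begin{equation}\label{eq:zeta}
G(x)\lesssim\zeta(r)H(x)\ \text{ for }|x|\ge r,\qquad L^2/k\lesssim\xi_2^2\lesssim kL^2,\qquad\chi\lesssim\zeta_0\xi_2^2.
\end{equation}
Among any disjoint subintervals of $[1,L]$, there are only $O(\log k)$ on which $\zeta$ varies by a factor larger than $2$. Call $r\in[e^{\sqrt k},L]$ \emph{regular} if $\zeta(r/k^2)\le2\zeta(r)$. Put $U_r=\Lambda_r\setminus\Lambda_{c_0r}$, with $c_0$ a small constant. For regular $r$,
\begin{equation}\label{eq:regular}
\chi(U_r):=\sum_{x\in U_r}G(x)\asymp\zeta(r)r^2,\qquad\sum_{x\in U_r}G(x)^2\asymp\zeta(r)^2.
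\end{equation}

We write $\ngl(X)$ for a quantity which is $O(k^{-p}X)$ for every fixed $p$. By \eqref{eq:apriori}, distances larger than $k^2L$ contribute $O(e^{-ck^2})$ to the sums below, which is smaller than any power of $1/L$. We discard them without comment, so that all distances are $O(k^2L)$. Finally, we use the elementary bounds
\begin{equation}\label{eq:3G}
H(a,w)H(w,b)\lesssim H(a,b)\big(H(a,w)+H(w,b)\big),\qquad\sum_{w\in S}H(a,w)\lesssim|S|^{1/2}.
\end{equation}

\subsection{The random current representation}

A \emph{graph} $D$ is a set of edges of $\Z^4$. Its two-point function $G_D$ increases with $D$. If $T$ is a set of vertices, $D\setminus T$ is obtained by deleting all edges which meet $T$. A current $\n:D\to\mathbb N$ has weight $w(\n)=\prod_e\beta^{\n_e}/\n_e!$, and its set of sources $\partial\n$ consists of its vertices of odd degree. Define
\[
\bZ_D^S[F]=\frac{\sum_{\partial\n=S}w(\n)F(\n)}{\sum_{\partial\n=\emptyset}w(\n)},\qquad\text{so that}\quad\bZ_D^S[1]=\langle\sigma_S\rangle_D.
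\]
Let $\bP_D^S$ and $\bE_D^S$ denote the normalised measure and its expectation. Several superscripts denote independent currents, and we omit $D$ when it is the full lattice. Identities are derived in finite volume and then passed to the limit.

An event is \emph{negligible} if its $\bZ$-weight is $\ngl(\prod H(a,b))$, where the product is over the source pairs $ab$ of the currents involved.

View $M=\n+\n'$ as a multigraph with labelled edges. The switching principle \cite{Aiz} says the following. If a sub-multigraph $\cK$ is determined by $M$ and lies in the graphs of both currents, then exchanging $\n$ and $\n'$ on $\cK$ preserves weights and changes both source sets by $\partial\cK$.

Let $\cC$ be the cluster in $M$ of the first source, and let $U_4$ be the Ursell four-point function. We use these standard consequences, valid on every graph:
\begin{gather}
\bZ_D^{ab,\emptyset}[\one_{z\in\cC}f(M)]=\bZ_D^{az,zb}[f(M)],\label{eq:sizebias}\\
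G_{D'}(a,b)\ge\bZ_D^{ab}[\text{the cluster of $a$ in $\n$ lies in }D']\qquad(D'\subset D),\label{eq:avoid}\\
\begin{aligned}
\Phi_{uv}(x,y):=\bZ_D^{ux,vy}[u\nleftrightarrow v]&=\bZ_D^{ux,\emptyset}[\one_{v\notin\cC}\,G_{D\setminus\cC}(v,y)]\\
&=G_D(u,x)G_D(v,y)+\tfrac12U_4(u,v,x,y),
\end{aligned}\label{eq:Phi}\\
\langle\sigma_x\sigma_y;\sigma_u\sigma_v\rangle_D=\Phi_{uv}(x,y)+\Phi_{vu}(x,y).\label{eq:energy}
\end{gather}

Let $T$ be the union of the clusters of $M$ which meet a given set $S$. If $F$ depends only on the currents off $T$, and $\mathcal N$ is the event that $T$ contains no source, then conditioning on $T$ gives
\begin{equation}\label{eq:T}
\bZ_D^{ab,a'b'}[\one_{\mathcal N}F]=\bE_D^{\emptyset,\emptyset}\big[\one_{\mathcal N}\,\bZ_{D\setminus T}^{ab,a'b'}[F]\big].
\end{equation}
The same holds if the second current is sourceless. In particular $\bP^{zx,\emptyset}[\cC\cap S=\emptyset]=\bE^{\emptyset,\emptyset}[\alpha_x]$ and $\bP^{zx,zy}[\cC\cap S=\emptyset]=\bE^{\emptyset,\emptyset}[\alpha_x\alpha_y]$, for some variables $\alpha_x,\alpha_y\in[0,1]$. We recover two inequalities from \cite[Appendix A]{ADC}:
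\begin{gather}
\bP^{zx,zy}[\cC\cap S\ne\emptyset]\ge\bP^{zx,\emptyset}[\cC\cap S\ne\emptyset],\label{eq:mono}\\
\bZ^{ab,\emptyset}[z,w\in\cC]\le G(a,z)G(z,w)G(w,b)+G(a,w)G(w,z)G(z,b).\label{eq:twopt}
\end{gather}

\begin{Lem}\label{lem:vol}
Let $q$ be even. Then
\begin{equation}\label{eq:newman}
\bZ_D^{ab,\emptyset}[z_1,\dots,z_q\in\cC]\le\sum_{\pi,\pi'}\prod_{\{x,y\}\in\pi}G_D(x,y)\prod_{\{x,y\}\in\pi'}G_D(x,y),
\end{equation}
where $\pi$ pairs $a,b,z_1,\dots,z_q$ and $\pi'$ pairs $z_1,\dots,z_q$. Replace $G_D$ by $H$ on the right-hand side, and sum over points $z_i$ in a box of radius $r$ at mutual distances at least $r'\ge0$. The result is at most
\begin{equation}\label{eq:diagram}
C_q\Big(r^4\log\big(2+\tfrac r{1+r'}\big)\Big)^{q/2}H(a,b).
\end{equation}
Moreover, for regular $r$, the event $\{|\cC\cap\Lambda_r|>K\chi(U_r)\}$ is negligible under $\bZ^{ab,\emptyset}$.
\end{Lem}

\begin{proof}
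By switching, the left-hand side of \eqref{eq:newman} is at most $\langle\sigma_a\sigma_b\prod\sigma_{z_i}\rangle_D\langle\prod\sigma_{z_i}\rangle_D$. Newman's Gaussian inequality \cite{New} bounds each factor by its sum over pairings.

Together, $\pi$ and $\pi'$ form a path from $a$ to $b$ and at most $q/2$ cycles. By \eqref{eq:3G}, a path with $j$ interior points sums to $O(r^{2j})H(a,b)$. A cycle with $j$ points therefore sums to $O(r^{2j-4})\sum H(z,z')^2$, over two of its adjacent points. This gives \eqref{eq:diagram}.

Take first $r'=0$ and $q$ large. Outside a negligible event, each of $O(k^8)$ boxes of radius $r/k^2$ covering $\Lambda_r$ contains at most $r^2/k^3$ points of $\cC$. Suppose in addition that $V=|\cC\cap\Lambda_r|$ exceeds $K\chi(U_r)\gtrsim r^2/k$. Then $\cC\cap\Lambda_r$ contains at least $(V/2)^q$ tuples at mutual distances at least $r/k^2$. On such tuples, $G(z_i,z_j)\lesssim\zeta(r)H(z_i,z_j)$. The event thus has weight $O(k(\sqrt{\log k}/K)^q)H(a,b)$, and $q$ is arbitrary.
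\end{proof}

\paragraph{The backbone.} Explore a current from a vertex $a$ as follows. At the present vertex, the \emph{tip}, query the first unqueried incident edge in some fixed order. Cross it if the current there is odd. Stop when all edges at the tip have been queried.

Let $\omega$ be an initial segment of an exploration, with tip $z$ and $|\omega|$ crossed edges. We also write $\omega$ for its set of queried edges. Put $\tau=\tanh\beta$ and
\[
\rho_D(\omega)=\tau^{|\omega|}\,\bP_D^\emptyset[\n\text{ is even on }\omega].
\]
Then
\begin{equation}\label{eq:backbone}
\bZ_D^S[\omega\text{ occurs}]=\rho_D(\omega)\langle\sigma_S\sigma_a\sigma_z\rangle_{D\setminus\omega}.
\end{equation}
Given $\omega$, the rest is a current on $D\setminus\omega$ with sources $S\triangle\{a\}\triangle\{z\}$. If $S=\{a,b\}$, the complete exploration ends at $b$ and is called the \emph{backbone}.

Complete $\omega$ by declaring the remaining edges at its tip even. This multiplies $\rho_D$ by at least $2^{-8}$, and the map is at most $9$-to-one. Hence
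\begin{equation}\label{eq:partial}
\sum_{\omega:\ \text{tip }z}\rho_D(\omega)\lesssim G_D(a,z).
\end{equation}
In particular, backbones from $a$ to $b$ which visit $z_1,\dots,z_j$ in this order have total weight $\lesssim H(a,z_1)\cdots H(z_j,b)$.

\subsection{Crossings of annuli}

We first show that backbones are long. The logarithmic $\beta$-derivative of $\bP_D^\emptyset[\n\text{ is even on }\omega]$ equals
\[
\sum_{e\in\omega}\big(\tau-\langle\sigma_e\rangle_D\big)+\sum_{e\in D\setminus\omega}\big(\langle\sigma_e\rangle_{D\setminus\omega}-\langle\sigma_e\rangle_D\big),
\]
where $\sigma_e$ is the product of the two spins of $e$. This is nonpositive by Griffiths' inequality. So $\rho_{D,\beta}(\omega)\le e^{Ct|\omega|}\rho_{D,\beta-t}(\omega)$ for small $t>0$.

Let $r\ge e^{\sqrt k/2}$ and $t=k^6/r^2$. By \eqref{eq:Lchi}, $L(\beta_c-t)\lesssim r/k^2$. By \eqref{eq:apriori} and \eqref{eq:partial}, the explorations which join two given points at distance at least $r/10$ in at most $r^2/k^6$ steps have total weight $O(e^{-ck^2})$. This survives union bounds over polynomially many points in $L$. We may therefore assume, on any graph:
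\begin{equation}\label{eq:long}
\text{\emph{a backbone visits $\gtrsim r^2/k^6$ vertices whenever it moves by $r/10$.}}
\end{equation}

\begin{Lem}\label{lem:cross}
Fix $c>0$, and let $r\ge e^{\sqrt k}$ and $R\ge\Theta^cr$. Let $\n_1,\n_2$ be independent currents on a graph $D$. Suppose each has zero or two sources, none of them in $\Lambda_{4R}\setminus\Lambda_{r/4}$. Let $\gamma_1,\gamma_2$ be their (possibly empty) backbones. Outside a negligible event:
\begin{enumerate}
\item[(i)] if the two sources of $\n_i$ are on the same side of the annulus $\Lambda_R\setminus\Lambda_r$, then $\gamma_i$ does not cross it; otherwise $\gamma_i$, started from the inner source, does not return to $\Lambda_r$ after leaving $\Lambda_R$;
\item[(ii)] every path of $\n_1+\n_2$ which crosses the annulus meets $\gamma_1\cup\gamma_2$.
\end{enumerate}
\end{Lem}

\begin{proof}
We may assume $R=\Theta^cr$. By \eqref{eq:long} and Markov's inequality, when $a,b\notin\Lambda_{4s}(w)$,
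\begin{equation}\label{eq:hit}
\bZ_D^{ab}[\text{the backbone meets }\Lambda_s(w)]\lesssim k^6s^2H(a,w)H(w,b)+e^{-ck^2}.
\end{equation}
With \eqref{eq:3G}, this proves (i) when both sources are outside. When both are inside, count the visits to $\Lambda_R\setminus\Lambda_{R/2}$: a crossing has weight $\lesssim k^6R^{-2}$. In the last case, count pairs made of a visit to $\Lambda_R\setminus\Lambda_{R/2}$ and a later visit to $\Lambda_{2r}$. A return has weight $\lesssim k^{12}(r/R)^2H(a,b)$.

For (ii), set $\theta=\Theta^{-c/10}$. Cover $\Lambda_{2r}\setminus\Lambda_r$ by $O(\theta^{-4})$ boxes of radius $\theta r$. By \eqref{eq:hit}, the number of boxes within distance $2\theta r$ of both backbones has integral $\lesssim k^{12}\prod H(a,b)$. Outside a negligible event, there is thus $r_1\in[r,2r]$ such that no point of norm $r_1$ is within distance $2\theta r$ of both backbones. Choose $R_1\in[R/2,R]$ in the same way, with distance $2\theta R$.

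Condition on the backbones. What remains are independent sourceless currents on $D_i=D\setminus\gamma_i$. A crossing which avoids the backbones connects, within $D_1\cap D_2$, some $u$ with $|u|=r_1$ to some $v$ with $|v|=R_1$. Switch along such a connection. Both currents now have sources $u,v$.

One of the original backbones, say $\gamma_1$, is at distance more than $2\theta r$ from $u$. So $D_2$ and $D_1\cap D_2$ coincide in $\Lambda_{\theta r}(u)$. Apply \eqref{eq:long} to the second current, explored from $u$. The cluster of $u$ in $D_1\cap D_2$ has $\gtrsim(\theta r)^2/k^6$ points near $u$. Likewise it has $\gtrsim(\theta R)^2/k^6$ points near $v$. These conclusions concern only the sum of the currents, so they also hold before switching.

On the other hand, by switching, two points are connected within $D_1\cap D_2$ with probability at most $G^2$. The expected number of connected pairs in $\Lambda_{3r}\times(\Lambda_{2R}\setminus\Lambda_{R/4})$ is thus $O(r^4)$. A crossing therefore has conditional probability $\lesssim k^{12}\theta^{-4}(r/R)^2=\ngl(1)$.
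\end{proof}

We often apply the lemma to several consecutive subannuli. For instance, outside a negligible event, a single current whose sources all lie on one side of an annulus of ratio $\Theta^c$ has no path crossing it.

\subsection{The mixing property}

Given radii $r<R$, call an edge \emph{inner} if it meets $\Lambda_r$, and \emph{outer} if it is not contained in $\Lambda_R$. Below, $E$ and $F$ are $[0,1]$-valued functions of the current on the inner and on the outer edges respectively. Suppose that $D$ contains all the other edges. Let $\Din$ be $D$ together with all outer edges, and $\Dout$ be $D$ together with all inner edges.

Consider the radii $(r/\Theta,\Theta r)$. For $y\in U_r$, let $\cS_y$ be the event that $M=\n+\n'$ has a sub-multigraph $\cK$ which contains no inner edge, contains all outer edges of $M$, and satisfies $\partial\cK\cap\Lambda_{\Theta r}=\{y\}$. This event depends only on the non-inner edges which meet $\Lambda_{\Theta r}$.

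\begin{Lem}\label{lem:exchange}
Let $r\ge\Theta^2e^{\sqrt k}$, and let $D$ contain all edges meeting $\Lambda_{\Theta^2r}\setminus\Lambda_{r/\Theta^2}$. Let $a\in\Lambda_{r/\Theta}$, $b\notin\Lambda_{\Theta r}$ and $y\in U_r$. If $\n'$ is an independent sourceless current on the full lattice, then
\begin{align}
\bE_D^\emptyset[EF]&=\bE_{\Din}^\emptyset[E]\,\bE_{\Dout}^\emptyset[F]+\ngl(1),\label{eq:ex0}\\
\bZ_D^{ab}\otimes\bP^\emptyset\big[E(\n)\one_{\cS_y}F(\n)\big]&=\bZ_{\Din}^{ay}[E]\,\bZ_{\Dout}^{yb}[F]+\ngl\big(H(a,y)H(y,b)\big).\label{eq:ex1}
\end{align}
Also, let $V\in[0,1]$ depend on the edges meeting an annulus $\Lambda_R\setminus\Lambda_s$, with $s\ge\Theta e^{\sqrt k}$. If a graph $D'$ contains all edges meeting $\Lambda_{\Theta R}\setminus\Lambda_{s/\Theta}$, then for all $a',b'$,
\begin{equation}\label{eq:dom}
\bZ_{D'}^{a'b'}[V]\le\bZ^{a'b'}[V]+\ngl(H(a',b')).
\end{equation}
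\end{Lem}

\begin{proof}
On $\cS_y$, choose $\cK$ as a function of $M$ and exchange the two currents on $\cK$. This swaps their outer parts entirely. It is a weight-preserving bijection onto the pairs $(\n_1,\n_2)\in\cS_y$, where $\n_1$ lives on $\Din$ with sources $a,y$, and $\n_2$ lives on $\Dout$ with sources $y,b$. Moreover $E(\n)=E(\n_1)$ and $F(\n)=F(\n_2)$.

For such pairs, $\cS_y$ holds outside a negligible event. Indeed, take for $\cK$ the components of $\n_2$ with no inner edge, together with the components of $\n_1$ with an outer edge, and apply Lemma \ref{lem:cross}.

The same argument applies without sources, and then the event is typical on both sides of the bijection. So the product of the two partition functions changes by a factor $1+\ngl(1)$. This proves \eqref{eq:ex0} and \eqref{eq:ex1}.

For \eqref{eq:dom}, add a sourceless current $\n'$ on the full lattice. Outside a negligible event, its components which meet the support of $V$ lie in $D'$. Together with $\n$, they form a sub-multigraph of $M\cap D'$ with sources $a',b'$ which contains all edges of $M$ in that support. Switching on such a sub-multigraph, chosen as a function of $M$, moves the sources and the value of $V$ to $\n'$.
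\end{proof}

Let $x_*=L\e_1$ and $\bP_*=\bP^{0x_*}$.

\begin{Thm}[Mixing]\label{thm:mix}
Let $r\ge e^{\sqrt k}$ and $\Xi r\le R\le L/2$. Let $D$ contain all edges which are neither inner nor outer for the radii $(r,R)$. For $a\in\Lambda_r$ and $b\notin\Lambda_R$,
\[
\bZ_D^{ab}[EF]=\frac{\bZ_{\Din}^{ax_*}[E]}{G(x_*)}\,\bZ_{\Dout}^{0b}[F]+\ngl(H(b)).
\]
\end{Thm}

Applied to one current at a time, the theorem extends to functions $E,F$ of finitely many independent currents.

\begin{proof}
Fix $p$ and let $J=\lceil pK\log k\rceil$. Choose $2J$ regular radii $r_1<\dots<r_{2J}$ such that consecutive terms of $r,r_1,\dots,r_{2J},R$ have ratio at least $\Theta^3$. There is room for this, since $J\log\Theta=o(\log\Xi)$ and only $O(\log k)$ disjoint intervals need to be skipped.

For each $j$, take a fresh sourceless current $\n'_j$ on the full lattice. Using $\n+\n_j'$ and the radii $(r_j/\Theta,\Theta r_j)$, define
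\[
N_j=\frac1{\chi(U_{r_j})}\sum_{y\in U_{r_j}}\one_{\cS_y},\qquad X_j=\min(1,N_j/K).
\]
We omit the currents $\n_j'$ from the notation.

We first check that the truncation is harmless. The exchange in Lemma \ref{lem:exchange} preserves $N_j$. Using it, then \eqref{eq:dom} for both currents, then \eqref{eq:sizebias}, we get
\begin{align*}
\bZ_D^{ab}[N_j\one_{N_j>K}]&\lesssim\sum_{y\in U_{r_j}}\frac{\bZ^{ay,yb}[N_j>K]}{\chi(U_{r_j})}+\ngl(H(b))\\
&=\bZ^{ab,\emptyset}\Big[\frac{|\cC\cap U_{r_j}|}{\chi(U_{r_j})}\one_{N_j>K}\Big]+\ngl(H(b)).
\end{align*}
Since $\cS_y$ implies $y\in\cC$, this is $\ngl(H(b))$ by Lemma \ref{lem:vol} and Cauchy--Schwarz. So for inner and outer functions $E',F'$ at the $j$th pair of radii, and any $a\in\Lambda_{r_j/\Theta}$,
\begin{equation}\label{eq:star}
\bZ_D^{ab}[E'X_jF']=\frac1{K\chi(U_{r_j})}\sum_{y\in U_{r_j}}\bZ_{\Din}^{ay}[E']\,\bZ_{\Dout}^{yb}[F']+\ngl(H(b)).
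\end{equation}

Next, on the full lattice, set $\psi_j(a)=\bZ^{ab}[\prod_{l=j}^J(1-X_l)]$. By \eqref{eq:star},
\[
\psi_j(a)=\psi_{j+1}(a)-\frac1{K\chi(U_{r_j})}\sum_{y\in U_{r_j}}G(a,y)\psi_{j+1}(y)+\ngl(H(b)).
\]
The gradient bound in \eqref{eq:basic} allows us to replace $G(a,y)$ by $G(y)$, and $\psi_{J+1}(y)=G(y,b)$ by $G(b)$. By downward induction,
\[
\psi_1(a)=(1-1/K)^JG(b)+\ngl(H(b)),
\]
because errors are amplified by at most $(1+2/K)^J\lesssim k^{2p}$. With \eqref{eq:dom}, we conclude that
\begin{equation}\label{eq:rem}
\bZ_D^{ab}\Big[\prod_{l=1}^J(1-X_l)\Big]\lesssim k^{-p}H(b).
\end{equation}
The same holds for the product over $J<l\le2J$, for any $a\in\Lambda_{r_J}$.

Now expand
\[
1=\sum_{j\le J}X_j\prod_{l<j}(1-X_l)+\prod_{l\le J}(1-X_l).
\]
By \eqref{eq:star} and \eqref{eq:rem},
\[
\bZ_D^{ab}[EF]=\sum_{y\in\Lambda_{r_J}}\kappa(y)\bZ_{\Dout}^{yb}[F]+O(k^{-p}H(b)).
\]
Here $\kappa\ge0$ does not depend on $b$, $F$ or $\Dout$, and $\sum\kappa\lesssim p\log k$.

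To treat $\bZ_{\Dout}^{yb}[F]$, expand in the opposite order:
\[
1=\sum_{J<j\le2J}X_j\prod_{j<l\le2J}(1-X_l)+\prod_{J<l\le2J}(1-X_l).
\]
By \eqref{eq:star}, the $j$th term depends on $y$ only through $G(y,y')$ with $y'\in U_{r_j}$. The gradient bound then gives $\bZ_{\Dout}^{yb}[F]=\bZ_{\Dout}^{0b}[F]+O(k^{-p}H(b))$. Therefore
\[
\bZ_D^{ab}[EF]=\Big(\sum_y\kappa(y)\Big)\bZ_{\Dout}^{0b}[F]+O(k^{1-p}H(b)).
\]
Taking $F=1$, $b=x_*$ and $D=\Din$ identifies $\sum\kappa$ up to $O(k^{2-p})$. Since $p$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: the four-point function}

\subsection{The probability of an intersection}

Let $\succ$ be the lexicographic order. For the sum $M$ of two currents, let $\cC_r(z)$ be the cluster of $z$ in $M$ restricted to $\Lambda_r(z)$. Primes refer to an independent second pair of currents. Define the decreasing function
\[
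\lambda(r)=\bP_*^{\otimes4}\big[\cC_r(0)\cap\cC'_r(0)\text{ contains no point }\succ0\big].
\]

Suppose that both currents in $M$ have one source at $z$ and the other outside $\Lambda_{4\Theta r}(z)$. By Lemma \ref{lem:cross}, outside a negligible event,
\begin{equation}\label{eq:loc}
\cC\cap\Lambda_r(z)\subset\cC_{\Theta r}(z),\qquad\text{and for }w\notin\Lambda_{c_0r}(z):\quad w\in\cC\iff w\leftrightarrow\Lambda_{r/\Theta}(z).
\end{equation}
For the inclusion, follow a path from a point of $\cC\cap\Lambda_r(z)$ until it meets a backbone, then follow that backbone back to $z$. For the equivalence, a path from $w$ to $\Lambda_{r/\Theta}(z)$ must meet a backbone.

\begin{Prop}\label{prop:lambda}
One has $\lambda(\ell)\le k^{-0.93}\zeta_0^{-2}$.
\end{Prop}

\begin{proof}
Suppose not, so that $\lambda(\ell)\gtrsim1/k$. We can then find $\asymp k^{0.97}$ disjoint intervals $[r/\Xi^5,\Xi^5r]\subset[e^{\sqrt k},\ell]$ on which both $\zeta$ and $\lambda$ vary by a factor at most $2$. Fix one of them.

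Let $U^+=\{z\in U_r:z\succ0\}$. Let $\cC,\cC'$ be independent clusters under $\bP^{0x_*,\emptyset}$, and put $I=\cC\cap\cC'\cap U^+$. We claim that
\begin{equation}\label{eq:claim}
\bP[I\ne\emptyset]\gtrsim k^{-0.03}\zeta(r)^2\lambda(r).
\end{equation}

Set $s=r/\Xi^2$ and $Y_z=|I\setminus\Lambda_s(z)|$. Let $A_z$ be the event that $z\in I$ and that $\cC\cap\cC'\cap\Lambda_s(z)$ has no point $\succ z$. Two points at which this event occurs are more than $s$ apart. So, for every $B>0$,
\[
(1+B)\bP[I\ne\emptyset]\ge\sum_{z\in U^+}\big(\bP[A_z]-\bP[A_z,\ Y_z>B]\big).
\]
By \eqref{eq:sizebias}, conditioning on $z\in I$ produces four independent currents with a source at $z$. By \eqref{eq:loc} and Theorem \ref{thm:mix},
\[
\bP[A_z\mid z\in I]\ge\lambda(\Theta s)-\ngl(1).
\]
Also, $A_z$ implies the event defining $\lambda(s/\Xi^2)$, centred at $z$. By \eqref{eq:loc}, outside a negligible event, $Y_z$ is a function of the edges not contained in $\Lambda_{s/\Theta}(z)$. Hence
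\[
\bP[A_z,\ Y_z>B\mid z\in I]\le\lambda(s/\Xi^2)\,\bE[Y_z\mid z\in I]/B+\ngl(1).
\]
By \eqref{eq:regular}, $\sum_z\bP[z\in I]\asymp\zeta(r)^2$. By \eqref{eq:twopt} and \eqref{eq:zeta}, $\sum_z\bE[Y_z\one_{z\in I}]\lesssim\zeta(r)^4\log\Xi$. Taking for $B$ a large multiple of $\log\Xi=k^{0.03}$ proves \eqref{eq:claim}.

By \eqref{eq:mono}, applied to each cluster in turn, \eqref{eq:claim} also holds under $\bP_*^{\otimes4}$. By \eqref{eq:loc}, up to a negligible event, $I\ne\emptyset$ says that some $w\in U^+$ is connected to $\Lambda_{r/\Theta}$ inside $\Lambda_{\Theta r}$ in both $M$ and $M'$. It also implies that $\cC_\ell(0)\cap\cC_\ell'(0)$ has a point $\succ0$. By Theorem \ref{thm:mix}, these annulus events for the different intervals are independent up to errors $\ngl(1)$. Thus
\[
\lambda(\ell)\le\exp\big(-ck^{0.94}\zeta_0^2\lambda(\ell)\big)+\ngl(1)=\ngl(1),
\]
a contradiction.
\end{proof}

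Set $h=k^{-0.9}$.

\begin{Cor}\label{cor:mass}
Fix $P$. If $L/\Xi^P\le|u-v|\le L$, then $\sum_{x,y}|U_4(u,v,x,y)|\lesssim h\chi^2$.
\end{Cor}

\begin{proof}
By \eqref{eq:Phi} and \eqref{eq:avoid}, $|U_4|\le2\bZ^{ux,\emptyset,vy,\emptyset}[\cC\cap\cC'\ne\emptyset]$. Sum over the position $z$ of the largest point of $\cC\cap\cC'$, and apply \eqref{eq:sizebias}. If $z$ is farther than $\Xi\ell$ from the four sources, Theorem \ref{thm:mix} bounds its contribution by
\[
\lambda(\ell)\prod_{a\in\{u,v,x,y\}}G(z,a)+\ngl\Big(\prod_aH(z,a)\Big).
\]
The other positions contribute $\ngl(\chi^2)$ in total. Summing and using \eqref{eq:zeta}, we obtain a bound of order
\[
\lambda(\ell)\zeta_0^2\chi^2\log(k^2L/|u-v|)+\ngl(\chi^2)\lesssim h\chi^2.\qedhere
\]
\end{proof}

\subsection{Thin sets}

For a set $W$ of vertices, let
\[
\phi_W(w)=\bP_*^{\otimes2}\big[w+\cC_\ell(0)\text{ contains no point of $W$ which is }\succ w\big].
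\]
Say that $W$ is \emph{thin around $z$} if
\begin{equation}\label{eq:thin}
\sum_{w\in W\cap\Lambda_r(z)}\big(\phi_W(w)+k^{-1}\big)\lesssim k^{-2/5}\,r^2/\zeta_0\qquad\text{for all }r\ge\sqrt L.
\end{equation}
The implicit constant will be increased a bounded number of times. Since $\phi_W$ decreases with $W$, a union of two thin sets is thin. One may also replace $z$ by a neighbour. A thin set satisfies $|W\cap\Lambda_r(z)|\lesssim k^2r^2$ for $r\ge\sqrt L$.

We say that $W$ \emph{covers} a set of edges if each of these edges has an endpoint in $W$.

\begin{Lem}\label{lem:thin}
Suppose that the edges missing from $D$ are covered by a set $W_0$ which is thin around $b$. Then under $\bZ_D^{ab,\emptyset}$, the cluster $\cC$ is thin around $b$ outside a negligible event.
\end{Lem}

\begin{proof}
It suffices to treat each of the $O(k)$ relevant dyadic values of $r$. By Lemma \ref{lem:vol}, $|\cC\cap\Lambda_r(b)|\le k^{0.55}r^2$ outside a negligible event. This handles the term $k^{-1}$.

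Let $N$ be the set of points of $\Lambda_r(b)$ within distance $\Xi^2\ell$ of $W_0\cup\{a,b\}$. By \eqref{eq:sizebias} and \eqref{eq:3G},
\[
\bZ_D^{ab,\emptyset}\big[|\cC\cap N|\big]\lesssim|N|^{1/2}H(a,b)\lesssim k\Xi^4\ell^2rH(a,b)=\ngl\big(r^2H(a,b)\big).
\]
So these points may be ignored.

Fix an even $q$, and points $z_1,\dots,z_q\in\Lambda_r(b)\setminus N$ at mutual distances larger than $\Xi^2\ell$. Let $S_i$ be the set of points $\succ z_i$ in an independent copy of $z_i+\cC_\ell(0)$ under $\bP_*^{\otimes2}$. Then $\prod_i\phi_\cC(z_i)$ is the conditional probability, given $\cC$, that $\cC$ avoids $S=\bigcup S_i$.

Given $S$, apply \eqref{eq:T}, and then \eqref{eq:newman} on the graph $D\setminus T$. By Lemma \ref{lem:cross}, outside a negligible event, $T=\bigcup T_i$, where $T_i$ is the cluster of $S_i$ inside $\Lambda_{\Theta\ell}(z_i)$. Put
\[
e_i=G_{\Z^4\setminus T_i}(z_i,z_i+x_*)/G(x_*).
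\]
Monotonicity in the graph and Theorem \ref{thm:mix}, applied at each end, give
\[
G_{D\setminus T}(z_i,z_j)\le e_ie_jG(z_i,z_j)+\ngl(H(z_i,z_j)).
\]
Similarly $G_{D\setminus T}(z_i,a)\le e_iG(z_i,a)+\ngl(H(z_i,a))$, and the same holds for $b$.

Each $z_i$ occurs twice in each term of \eqref{eq:newman}, so these bounds produce the factor $\prod e_i^2$. By \eqref{eq:ex0}, its expectation is $\prod_i\bE^{\emptyset,\emptyset}[e_i^2]+\ngl(1)$. By \eqref{eq:T}, $\bE^{\emptyset,\emptyset}[e_i^2]$ equals, up to $\ngl(1)$, the $\bP_*^{\otimes2}$-probability that $z_i+\cC$ avoids $S_i$. The average of this probability over $S_i$ is at most $\lambda(\ell)$.

Now sum over the tuples, using \eqref{eq:zeta}, \eqref{eq:diagram} and Proposition \ref{prop:lambda}:
\[
\bZ_D^{ab,\emptyset}\Big[\sum_{z_1,\dots,z_q}\prod_i\one_{z_i\in\cC}\,\phi_\cC(z_i)\Big]\lesssim\big(k^{-0.93}\zeta_0^{-2}\cdot\zeta_0k^{1/2}r^2\big)^qH(a,b)=\big(k^{-0.43}r^2/\zeta_0\big)^qH(a,b).
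\]
Let $Y$ be the sum of $\phi_\cC$ over $(\cC\cap\Lambda_r(b))\setminus N$. If $Y\ge k^{-2/5}r^2/\zeta_0$, then $Y$ is much larger than $(\Xi^2\ell)^4$. In that case the sum over tuples is at least $(Y/2)^q$. Markov's inequality with $q$ arbitrary concludes the proof.
\end{proof}

The next lemma says that deleting a thin set changes the two-point function from a given vertex, to leading order, only by a constant factor.

\begin{Lem}\label{lem:leg}
Let $B$ be a set of edges covered by a set $W$ which is thin around $0$. Let $g(y)=G_{\Z^4\setminus B}(0,y)$ and $\Sigma=\sum_yg(y)$. Then
\[
\sum_y\Big(1+\frac{|y|^2}{\xi_2^2}\Big)\Big|g(y)-\frac\Sigma\chi G(y)\Big|\lesssim k^{-1/3}\Sigma+\ngl(\chi).
\]
\end{Lem}

\begin{proof}
Fix $j\ge1$; constants may depend on $j$. By the pigeonhole principle, choose $s_j\in[L/\Xi^{2j},2L/\Xi^{2j}]$ such that the shell $\Lambda_{s_j+\Xi^2\ell}\setminus\Lambda_{s_j-1}$ contains $O(k^2s_j\Xi^2\ell)$ points of $W$. Let $D_j$ be obtained by deleting only the edges of $B$ contained in $\Lambda_{s_j}$. By Theorem \ref{thm:mix}, there is $e_j\in[0,1]$ such that
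\begin{equation}\label{eq:ej}
G_{D_j}(0,y)=e_jG(y)+\ngl(H(y))\qquad\text{for }|y|>\Xi s_j.
\end{equation}
The remaining $y$ contribute $\ngl(\chi)$ to the sums below.

Let $W'=W\setminus\Lambda_{s_j-1}$. By \eqref{eq:avoid},
\[
0\le G_{D_j}(0,y)-g(y)\le\bZ_{D_j}^{0y,\emptyset}[\cC\cap W'\ne\emptyset].
\]
Sum over the largest point $w$ of $\cC\cap W'$, and apply \eqref{eq:sizebias}. The terms with $w$ in the shell, or with $|w-y|\le\Xi^2\ell$, are at most $H(w)G(w,y)$ up to a constant. They contribute $\ngl(\chi)$ after the weighted sum over $y$.

For any other $w$, Theorem \ref{thm:mix} centred at $w$ bounds the term by
\[
\phi_W(w)G_{D_j}(0,w)G(w,y)+\ngl\big(H(w)H(w,y)\big).
\]
Moreover $G_{D_j}(0,w)\le G_{D_{j+1}}(0,w)=e_{j+1}G(w)+\ngl(H(w))$. Thus
\[
\sum_y\Big(1+\frac{|y|^2}{\xi_2^2}\Big)|g(y)-e_jG(y)|\lesssim e_{j+1}\chi\sum_{w\in W'}\phi_W(w)G(w)\Big(1+\frac{|w|^2}{\xi_2^2}\Big)+\ngl(\chi).
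\]

Let $\bar G(r)=\max_{|w|\ge r/2}G(w)$. By \eqref{eq:thin}, the last sum is at most a constant times
\[
\frac{k^{-2/5}}{\zeta_0}\sum_r\Big(r^2\bar G(r)+\frac{r^4\bar G(r)}{\xi_2^2}\Big),
\]
where $r$ runs over the $O(k^{0.03})$ dyadic scales between $s_j/2$ and $O(k^2L)$. We have $r^2\bar G(r)\lesssim\zeta_0$. The MMS inequalities and \eqref{eq:zeta} give $\sum_rr^4\bar G(r)\lesssim\chi\lesssim\zeta_0\xi_2^2$. Hence
\begin{equation}\label{eq:legj}
\sum_y\Big(1+\frac{|y|^2}{\xi_2^2}\Big)|g(y)-e_jG(y)|\lesssim k^{-1/3}e_{j+1}\chi+\ngl(\chi).
\end{equation}
In particular $e_j\chi\le\Sigma+C_jk^{-1/3}e_{j+1}\chi+\ngl(\chi)$. Iterating any fixed number of times, and using $e_j\le1$, gives $e_2\chi\lesssim\Sigma+\ngl(\chi)$. The lemma now follows from \eqref{eq:legj} with $j=1$.
\end{proof}

\subsection{Cancellation of the first order}

Define
\[
\cL f=\sum_{x,y}\big(|x-y|_2^2-2\xi_2^2\big)f(x,y).
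\]
For $f(x,y)=G(u,x)G(v,y)$, one has $\cL f=|u-v|_2^2\chi^2$. In particular, $\cL$ annihilates $G(x)G(y)$.

\begin{Prop}\label{prop:U4}
Fix $P$. If $L/\Xi^P\le|u-v|\le L$, then
\[
\sum_{x,y}|x-y|_2^2\,|U_4(u,v,x,y)|\lesssim h\chi^2\xi_2^2,\qquad|\cL U_4(u,v,\cdot,\cdot)|\lesssim k^{-1/3}h\chi^2\xi_2^2.
\]
\end{Prop}

\begin{proof}
We may take the four points distinct, as coinciding points contribute $\ngl(\chi^2\xi_2^2)$. Explore from $u$ a current with sources $u,v,x,y$, and write $G_\omega=G_{\Z^4\setminus\omega}$. By \eqref{eq:backbone},
\[
-U_4=\sum_{\gamma:u\to x}\rho(\gamma)(G-G_\gamma)(v,y)+\sum_{\gamma:u\to y}\rho(\gamma)(G-G_\gamma)(v,x)+\sum_{\gamma:u\to v}\rho(\gamma)(G-G_\gamma)(x,y),
\]
where the sums are over complete explorations.

For an incomplete exploration $\omega$, let $e(\omega)$ be the next edge to be queried, and put $\delta_\omega=G_\omega-G_{\omega\cup\{e(\omega)\}}\ge0$. Telescope $G-G_\gamma$ along the initial segments $\omega$ of $\gamma$. Then sum over the continuations of $\omega$, using \eqref{eq:backbone}. This gives $-U_4=\sum_zm(z,x,y)$, where
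\[
m(z,x,y)=\sum_{\omega:\ \text{tip }z}\rho(\omega)\big[G_\omega(z,x)\delta_\omega(v,y)+G_\omega(z,y)\delta_\omega(v,x)+G_\omega(z,v)\delta_\omega(x,y)\big].
\]
The function $m$ is nonnegative and symmetric in $x,y$.

Write $e=e(\omega)$ and $D=\Z^4\setminus(\omega\cup\{e\})$. Adding back the edge $e$ and using \eqref{eq:Phi} and \eqref{eq:energy}, we find, for any $a$,
\begin{align*}
\delta_\omega(a,y)&=\frac{\tau\langle\sigma_a\sigma_y;\sigma_e\rangle_D}{1+\tau\langle\sigma_e\rangle_D}\\
&=\frac\tau{1+\tau\langle\sigma_e\rangle_D}\sum_{(z',z'')}\bZ_D^{az'',\emptyset}\big[\one_{z'\notin\cC}\,G_{D\setminus\cC}(z',y)\big].
\end{align*}
Here $(z',z'')$ runs over the two orientations of $e$. Use this formula in the first and third terms of $m$. We obtain
\[
m(z,x,y)=\int G_{\Z^4\setminus B}(z',y)\,\nu_{z,x}(dB,dz'),
\]
where $|z'-z|\le1$ and the positive measure $\nu_{z,x}$ does not depend on $y$. The set $B$ is either $\omega$, or the union of $\omega$, $e$ and the edges meeting $\cC$. By \eqref{eq:partial}, $\nu_{z,x}$ has total mass $\lesssim Q:=H(u,z)H(v,z)H(x,z)$.

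The $\nu_{z,x}$-mass of the sets $B$ which are not covered by a set thin around $z$ is $\ngl(Q)$. To see this, complete $\omega$ to a backbone from $u$ to $z$ as in \eqref{eq:partial}. Its queried edges, which include $e$, are covered by the cluster of $u$ under $\bZ^{uz,\emptyset}$. That cluster is thin outside a negligible event, by Lemma \ref{lem:thin} with $W_0=\emptyset$. Given such an $\omega$, Lemma \ref{lem:thin} applies again to the cluster $\cC$ in $D$.

Put $m(z,x)=\sum_ym(z,x,y)$. Lemma \ref{lem:leg}, with the gradient bound to replace $z'$ by $z$, yields
\[
\sum_y\Big(1+\frac{|y-z|^2}{\xi_2^2}\Big)\Big|m(z,x,y)-m(z,x)\frac{G(z,y)}\chi\Big|\lesssim k^{-1/3}m(z,x)+\ngl(\chi Q).
\]
Let $m_0=\sum_{z,x,y}m(z,x,y)$. Corollary \ref{cor:mass} gives $m_0\lesssim h\chi^2$. Sum the last display over $z$ and $x$, and use the symmetry of $m$. Up to errors $\ngl(\chi^2\xi_2^2)$,
\[
\sum|x-z|_2^2\,m=\sum|y-z|_2^2\,m=\xi_2^2m_0\big(1+O(k^{-1/3})\big).
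\]
Next use the same display with the weight $|x-z|_2$, together with $\sum_y(y-z)G(z,y)=0$. By Cauchy--Schwarz, up to the same errors,
\[
\Big|\sum(x-z)\cdot(y-z)\,m\Big|\lesssim k^{-1/3}\xi_2\sum|x-z|_2\,m\lesssim k^{-1/3}\xi_2^2m_0.
\]
Expanding $|x-y|_2^2=|(x-z)-(y-z)|_2^2$ proves both claims.
\end{proof}

\subsection{Proof of the theorem}

Let $\Phi=\Phi_{0\e_1}$ and $\Gamma=\chi^{-2}\sum_{x,y}\Phi(x,y)$. Write $'$ for the derivative in $\beta$. By \eqref{eq:energy} and the lattice symmetries, $\chi'=8\Gamma\chi^2$ and $(\chi\xi_2^2)'=8\sum|x-y|_2^2\Phi(x,y)$. Therefore
\begin{equation}\label{eq:deriv}
\Big(\log\frac{\xi_2^2}\chi\Big)'=\frac{8\,\cL\Phi}{\chi\xi_2^2}.
\end{equation}
It remains to transfer Proposition \ref{prop:U4} from distant sources to neighbouring ones.

\begin{Lem}\label{lem:final}
One has $|\cL\Phi|\lesssim k^{-6/5}\Gamma\chi^2\xi_2^2+\ngl(\chi^2\xi_2^2)$.
\end{Lem}

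\begin{proof}
For integers $j\le8$, let $r_j=\lfloor L/\Xi^{9-j}\rfloor$. Only a bounded range of $j$ is used at a time, and we ignore rounding. Work under $\bZ^{0x,vy}$, with $v\in\Lambda_{r_1}$. We may assume $x,y\notin\Lambda_{r_8}$, since other endpoints contribute negligibly. Define the events:
\begin{itemize}
\item $\cD_j$: the vertices $0$ and $v$ are not connected inside $\Lambda_{r_j}$;
\item $\cF_{i,j}$: a path of $\n_1$ and a path of $\n_2$, both crossing $\Lambda_{r_j}\setminus\Lambda_{r_i}$, are connected by $\n_1+\n_2$ within this annulus;
\item $\cF_{i,\infty}$: the vertices $x$ and $y$ are connected by edges not contained in $\Lambda_{r_i}$.
\end{itemize}
Up to negligible events, and for $v\in\Lambda_{r_{j-2}}$ in the second equality,
\begin{equation}\label{eq:cover}
\{0\leftrightarrow v\}=\cD_3^c\cup\cF_{2,5}\cup\cF_{4,7}\cup\cF_{6,\infty}=\cD_j^c\cup\cF_{j-1,\infty}.
\end{equation}
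Indeed, by Lemma \ref{lem:cross}, a crossing path of $\n_i$ meets the backbone $\gamma_i$. So each event on the right implies $0\leftrightarrow v$. Conversely, take a shortest path from $\gamma_1$ to $\gamma_2$. By Lemma \ref{lem:cross}(ii), it does not cross the middle third (in logarithmic scale) of any overlap between consecutive regions. It therefore lies in one region, away from its boundary. By Lemma \ref{lem:cross}(i), the portions of the backbones through its endpoints extend across that region without leaving it.

By Theorem \ref{thm:mix}, the weight of $\cF_{i,j}$ changes negligibly when $v$ moves within $\Lambda_{r_{i-1}}$. Take $v=r_{i-1}\e_1$ and use \eqref{eq:Phi}, Corollary \ref{cor:mass} and Proposition \ref{prop:U4}. We get
\begin{equation}\label{eq:Fbound}
\sum_{x,y}\Big(1+\frac{|x-y|_2^2}{\xi_2^2}\Big)\bZ^{0x,0y}[\cF_{i,\infty}]\lesssim h\chi^2,\qquad\bP_*^{\otimes2}[\cF_{2,5}]\lesssim h.
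\end{equation}
Put $\Gamma_j(v)=\bZ^{0x_*,vx_*}[\cD_j]/G(x_*)^2$. By the second equality in \eqref{eq:cover}, $\cD_j$ is contained in $\{0\nleftrightarrow v\}\cup(\cD_{j-2}\cap\cF_{j-1,\infty})$, up to a negligible event. Theorem \ref{thm:mix} and \eqref{eq:Fbound} then give
\[
\Gamma_j(\e_1)\le\Gamma+C_jh\Gamma_{j-2}(\e_1)+\ngl(1).
\]
Iterating any fixed number of times, we obtain
\begin{equation}\label{eq:Gamma}
\Gamma_3(\e_1)\le\Gamma_1(\e_1)\lesssim\Gamma+\ngl(1).
\end{equation}

Identify events with their indicators. By the first equality in \eqref{eq:cover}, the indicator of $\{0\nleftrightarrow v\}$ is
\[
\cD_3(1-\cF_{2,5})(1-\cF_{4,7})-\cD_3\cdot(1-\cF_{4,7})\cF_{6,\infty}+\cD_3\cF_{2,5}(1-\cF_{4,7})\cF_{6,\infty}.
\]
The first term is an inner function at radius $r_7$. The second is a product of an inner and an outer function for the radii $(r_3,r_4)$. The third is at most $\cD_3\cF_{2,5}\cdot\cF_{6,\infty}$, which is such a product for the radii $(r_5,r_6)$. Theorem \ref{thm:mix} therefore gives
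\[
\Phi_{0v}(x,y)=a_vG(x)G(y)-\Gamma_3(v)\Psi(x,y)+O\big(b_v\bZ^{0x,0y}[\cF_{6,\infty}]\big)+\ngl\big(H(x)H(y)\big).
\]
Here $a_v=O(1)$ does not depend on $x,y$, and
\[
\Psi(x,y)=\bZ^{0x,0y}[(1-\cF_{4,7})\cF_{6,\infty}],\qquad b_v=\frac{\bZ^{0x_*,vx_*}[\cD_3\cap\cF_{2,5}]}{G(x_*)^2}.
\]
Note that $\Psi$ does not depend on $v$. Applying $\cL$ and \eqref{eq:Fbound},
\begin{equation}\label{eq:key}
\big|\cL\Phi_{0v}+\Gamma_3(v)\cL\Psi\big|\lesssim b_vh\chi^2\xi_2^2+\ngl(\chi^2\xi_2^2).
\end{equation}

Take first $v=r_1\e_1$. By Theorem \ref{thm:mix}, Corollary \ref{cor:mass} and \eqref{eq:Fbound}, $\Gamma_3(v)\ge1-Ch$ and $b_v\lesssim h$. By \eqref{eq:Phi} and Proposition \ref{prop:U4}, $|\cL\Phi_{0v}|\lesssim k^{-1/3}h\chi^2\xi_2^2$. So \eqref{eq:key} gives
\[
|\cL\Psi|\lesssim(k^{-1/3}h+h^2)\chi^2\xi_2^2\lesssim k^{-6/5}\chi^2\xi_2^2.
\]
Take now $v=\e_1$. Since $\cD_3\subset\cD_1$, Theorem \ref{thm:mix} and \eqref{eq:Fbound} give $b_v\lesssim h\Gamma_1(\e_1)+\ngl(1)$. The lemma follows from \eqref{eq:key} and \eqref{eq:Gamma}.
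\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t=\beta_c-\beta$. By \eqref{eq:deriv}, Lemma \ref{lem:final}, \eqref{eq:AG} and \eqref{eq:Lchi},
\[
\Big|\Big(\log\frac{\xi_2^2}\chi\Big)'\Big|\lesssim k^{-6/5}\frac{\chi'}\chi+k^{-3}\chi\lesssim\frac{(\log\chi)'}{(\log\chi)^{6/5}}+\frac1{t(\log t)^2}.
\]
The integral of the right-hand side over $[\beta,\beta_c)$ is $O((\log\chi(\beta))^{-1/5})$. Hence $\log(\xi_2^2/\chi)$ converges to a finite limit at this rate.
\end{proof}

\end{document}
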